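\documentclass[12pt]{amsart}
\usepackage{mathpazo}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rank}{rank}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Fqbar}{\overline{\F}_q}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
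\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\Tbar}{\overline{T}}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}

\title[Nonvanishing for characters of composite order]{Nonvanishing of $L$-functions of characters of composite order over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\F_q$ be any finite field, and let $r>1$ be prime to $q$ and not a prime power. We show that $100\%$ of the Dirichlet characters of $\F_q[x]$ of order $r$ satisfy $L(\frac12,\chi)\neq0$. The same holds for every odd $r>1$ prime to $q$ when $q$ is not a square, and there is an analogue for twists of abelian varieties. For quadratic characters of prime conductor we show that the central value is never zero.
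\end{abstract}

\maketitle

\section{Introduction}

Let $q$ be a power of a prime $p$, put $K=\F_q(x)$, and fix an integer $r\geq2$ prime to $p$. Denote by $\cX_r(n)$ the set of primitive Dirichlet characters of $\F_q[x]$ of order $r$ whose conductor has degree at most $n$. The value $L(\frac12,\chi)$ is sometimes zero, by work of Li \cite{Li} and Donepudi--Li \cite{DL}. Chowla's nonvanishing conjecture therefore takes a statistical form over $K$: one expects that
\begin{equation}
h_{q,r}:=\limsup_{n\to\infty}\frac{\big|\{\chi\in\cX_r(n):L(\frac12,\chi)=0\}\big|}{|\cX_r(n)|}
\end{equation}
is zero.

For quadratic characters, Bui and Florea \cite{BF} obtained more than $94\%$ nonvanishing. Ellenberg, Li and Shusterman \cite{ELS} bounded the vanishing proportion by $O(q^{-1/276})$ for $q$ a power of a fixed prime, by reducing the $L$-function modulo an auxiliary prime. Density one was reached by Koymans, Pagano and Shusterman \cite{KPS} for imaginary characters and $q\equiv1\bmod8$, and by Shen \cite{Shen} in general.

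For $r\geq3$, the paper \cite{ELS} produces $\gg X/(\log X)^a$ nonvanishing characters of conductor at most $X$ for certain prime orders. Positive proportions in various families are due to David, Florea and Lal\'in \cite{DFL1,DFL2}. See also Hong \cite{Hong} for orders $3$, $4$ and $6$. Our main result gives density one, with no lower bound on $q$.

\begin{theorem}\label{thm:dirichlet}
Let $r\geq3$ be prime to $q$. Suppose that either
\begin{itemize}
\item $r$ is not a prime power; or
\item $r$ is a power of an odd prime $\ell$, and $\sqrt q$ is irrational or is an integer of even multiplicative order modulo $\ell$.
\end{itemize}
Then $h_{q,r}=0$.
\end{theorem}

Thus $100\%$ of sextic $L$-functions are nonzero at $\frac12$ over every finite field of characteristic at least $5$. The theorem leaves out powers of $2$, and it leaves out odd prime powers for some square values of $q$. Our argument does not reach these cases, and we do not prove a rate of convergence.

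Let $K_\chi/K$ be the cyclic extension attached to $\chi$, and $C_\chi$ the corresponding curve. The proof applies to all powers of $\chi$ at once, so it gives a statement about zeta functions.

\begin{corollary}\label{cor:curves}
Suppose that $q$ is not a square and that $r$ is odd and prime to $q$. Then $Z_{C_\chi}(\frac12)\neq0$ for a proportion $1-o(1)$ of $\chi\in\cX_r(n)$.
\end{corollary}

We can also twist a fixed abelian variety. For examples of vanishing in this setting, see Comeau-Lapointe, David, Lal\'in and Li \cite{CDLL}.

\begin{theorem}\label{thm:abelian}
Let $A$ be an abelian variety over $K$, and let $r\geq 3$ be prime to $q$.
\begin{enumerate}
\item Suppose that $r$ is not a prime power and that $A[\ell]$ is absolutely irreducible for some odd prime $\ell\mid r$. Then $L(A,\chi,1)\neq0$ for a proportion $1-o(1)$ of $\chi\in\cX_r(n)$.
\item Suppose that $r$ is odd, that $A$ is an elliptic curve, and that the Galois image on $A[\ell]$ contains $\SL_2(\F_\ell)$ for every prime $\ell\mid r$. Then $\rank A(K_\chi)=\rank A(K)$ for a proportion $1-o(1)$ of $\chi\in\cX_r(n)$.
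\end{enumerate}
\end{theorem}

Our last result has a short and independent proof. For a quadratic character whose conductor is irreducible of degree not divisible by $4$, central nonvanishing was proved in \cite{ELS}. Ellenberg and Shusterman \cite{ES} raise the problem of showing that vanishing has density zero among all irreducible conductors. In fact it never occurs.

\begin{theorem}\label{thm:prime}
Let $q$ be odd, and let $\chi$ be a quadratic character of $\F_q[x]$ with irreducible conductor. Then $L(\frac12,\chi)\neq0$, and every zero of $L(s,\chi)$ is simple.
\end{theorem}

As in \cite{ELS}, we study $L$-values $\ell$-adically. For Theorem~\ref{thm:dirichlet} we take an odd prime $\ell\mid r$, fix the prime-to-$\ell$ part $\chi'$ of $\chi$, and vary a few primes in the conductor of the $\ell$-part. This is the setting of Smith's method \cite{Smith}, which begins by controlling the residual Selmer group. When $r$ is a power of $\ell$, genus theory describes that group. Otherwise it is a piece of the $\ell$-torsion in the Jacobian of $C_{\chi'}$. Its distribution is then a Cohen--Lenstra problem, and the methods of \cite{EVW} require $q$ to be large.

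We avoid that problem in two steps. Proposition~\ref{prop:covers} shows, for every $q$, that the residual Selmer group has dimension $R=o(n)$. Proposition~\ref{prop:twists} shows that this weak bound suffices. We arrange the argument so that the Selmer group costs only a factor $e^{O(R)}$, while varying primes of degree $\gg n$ saves a factor $e^{-cn}$.

Both steps borrow ideas. The first adapts Demailly's construction of jet differentials \cite{Dem} and the interpolation with hidden derivatives recently used to decode Reed--Solomon codes \cite{BCPZZ,Jer}. Its conclusion is a tame function field form of the discriminant multiplicity and $\ell$-torsion conjectures; we need it as a tool and claim no priority for it. The second step uses Smith's idea of comparing the twists in a cube. It also uses repeated Cauchy--Schwarz, as do \cite{KPS}, where this device is credited to Smith, and \cite{Shen}. Following one fixed vector through successive levels, as in \eqref{eq:recursion} below, is also a feature of \cite{Shen}.

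\section{Main Theorem and Proof}

\subsection{Setup and Notations}\label{sec:setup}

We write $G_K$ for the absolute Galois group of $K$, $G_{K,S}$ for its largest quotient unramified outside $S$, and $G_v$ for the absolute Galois group of $K_v$. A prime is a monic irreducible $P\in\F_q[x]$, and $|P|=q^{\deg P}$. A set of places of total degree at most $n$ has $O(n/\log n)$ elements.

We regard a Dirichlet character $\chi$ as the character of $G_K$ sending the arithmetic Frobenius $\Frob_P$ to $\chi(P)$. Its restriction to $G_\infty$ is determined by $\chi|_{\F_q^\times}$. If $\chi$ has order prime to $p$, it is a product of nontrivial characters $\chi_P$ of distinct prime conductors $P$, which we call its \emph{components}.

Let $\ell$ be an odd prime dividing $r$, and fix an embedding $\overline\Q\subset\overline\Q_\ell$. Let $W$ be the ring of integers of a finite unramified extension of $\Q_\ell$. Let $\rho:G_K\to\GL_h(W)$ be continuous and unramified almost everywhere, with reduction $\bar\rho$. We call $(r,\ell,\rho)$ \emph{admissible} if:
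\begin{itemize}
\item[(A1)] the matrices $\bar\rho(g)$ span $M_h(W/\ell)$ over $\F_\ell$;
\item[(A2)] either $r$ is not a power of $\ell$, or $\bar\rho(g)$ is a scalar different from $1$ for some $g\in G_K$ acting trivially on $\mu_\ell$;
\item[(A3)] for every place $v$, no nonzero vector of $\rho$ or of $\rho^\vee(1)$ is fixed by an open subgroup of $G_v$.
\end{itemize}
Call $\chi$ \emph{exceptional} if $H^1(G_{K,S},\rho\otimes\chi\otimes\overline\Q_\ell)\neq0$, where $S$ consists of $\infty$ and the places ramified in $\rho$ or $\chi$.

\begin{theorem}\label{thm:main}
Let $(r,\ell,\rho)$ be admissible. Let $\tilde r$ be prime to $q$, and let $j$ be an element of order $r$ in $\Z/\tilde r\Z$. Then $\chi^j$ is exceptional for a proportion $o(1)$ of $\chi\in\cX_{\tilde r}(n)$.
\end{theorem}

The main case is $\tilde r=r$ and $j=1$.

\subsection{Covers with a prescribed branch locus}

\begin{proposition}\label{prop:covers}
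Fix a global function field $L$ and a finite group $\cG$. Uniformly over sets $S$ of places of total degree at most $n$, the number of tamely ramified homomorphisms $G_{L,S}\to\cG$ is at most $e^{o(n)}$.
\end{proposition}

We will attach a vector of algebraic functions to each cover, and construct many differential polynomials that vanish to high order at these vectors. We begin with the polynomials.

Fix positive integers $m$ and $d$. Take variables $y_{ij}$ for $1\leq i\leq m$ and $0\leq j<d$, and give $y_{ij}$ weight $j+1$. Let $\cM$ be the set of monomials $y^c$ of weight at most $N$. Put
\[
o(c)=\sum_{i,j}jc_{ij},\qquad |c|_i=\sum_jc_{ij},\qquad |c|=\sum_i|c|_i,
\]
\[
u=\frac N{md+1},\qquad H=1+\frac12+\dots+\frac1d,\qquad \bar o=N-u-mHu\geq0.
\]
Choose $y^c\in\cM$ at random, and consider the numbers $(j+1)c_{ij}/u$ together with $(N-o(c)-|c|)/u$. As $N\to\infty$ they become uniformly distributed on the simplex of $md+1$ nonnegative numbers with sum $md+1$. The limiting means are all $1$, and the limiting covariance matrix is at most the identity. Since $\sum j^{-2}<2$, we may fix $N=N(m,d)$ so large that $u\geq1$ and, for every set $I$ of variables,
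\begin{equation}\label{eq:variance}
\E\Big(\sum_{(i,j)\in I}c_{ij}-u\sum_{(i,j)\in I}\frac1{j+1}\Big)^2\leq4mu^2,
\qquad \E\big(o(c)-\bar o\big)^2\leq4mu^2.
\end{equation}
In particular $|c|_i$ is typically $Hu+O(u)$. The proof rests on the fact that $H$ is unbounded.

Write $D_t^j$ for the $j$th Hasse derivative with respect to $t$.

\begin{lemma}\label{lem:local}
Let $\mathfrak o=\Fqbar[[t]]$, $U\in\GL_m(\mathfrak o)$ and $s_0\in\mathfrak o^m$. Let $\alpha_1,\dots,\alpha_m\geq0$ be rational numbers with denominators prime to $p$ and with sum $\alpha$. There are $O_m((1+\alpha)u|\cM|)$ $\Fqbar$-linear conditions on a polynomial $Q$ in the $\mathfrak o$-span of $\cM$ which imply that
\[
\ord_tQ\big((t^jD_t^js_i)_{i,j}\big)\geq\bar o+\alpha Hu
\qquad\text{for all }s\in s_0+U\diag(t^{\alpha_i})\,\mathfrak o^m.
\]
\end{lemma}

\begin{proof}
Put $z=\diag(t^{-\alpha_i})U^{-1}(s-s_0)\in\mathfrak o^m$. Put $y_{ij}=t^jD_t^js_i$ and $y'_{ij}=t^{j+\alpha_i}D_t^jz_i$. By the Leibniz rule, $y'_{ij}$ equals $\sum_{i'}(U^{-1})_{ii'}y_{i'j}$ plus a fixed $\mathfrak o$-linear combination of $1$ and the $y_{i'j'}$ with $j'<j$. So the monomials $(y')^c$ form another basis of the $\mathfrak o$-span of $\cM$.

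The value of $(y')^c$ has order at least $o(c)+\sum\alpha_i|c|_i$. It therefore suffices that its coefficient in $Q$ have order at least $\bar o-o(c)+\sum\alpha_i(Hu-|c|_i)$. By \eqref{eq:variance}, this takes $O_m((1+\alpha)u)$ conditions on average over $c$.
\end{proof}

The next lemma is a variant of the Schwartz--Zippel lemma with multiplicities \cite{DKSS}.

\begin{lemma}\label{lem:mult}
Let $z=(z_1,\dots,z_k)$ have coordinates in an extension of a field $F$. Let $I$ be the set of $i$ for which $z_i$ is transcendental over $F(z_1,\dots,z_{i-1})$. Let $0\neq Q\in F[y_1,\dots,y_k]$ have leading monomial $y^c$ in the lexicographic order with $y_k$ most significant. Then the multiplicity of $Q$ at $z$ is at most $\sum_{i\notin I}c_i$.
\end{lemma}

\begin{proof}
Let $Q_1$ be the coefficient of $y_k^{c_k}$. By induction, there is a Hasse derivative $\partial$ in the first $k-1$ variables, of order at most $\sum_{i<k,\,i\notin I}c_i$, with $\partial Q_1(z)\neq0$. Then $\partial Q(z_1,\dots,z_{k-1},y_k)$ has degree exactly $c_k$. It vanishes at $z_k$ to order at most $c_k$, and it does not vanish there if $k\in I$.
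\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:covers}]
\emph{Step 1: reductions.} Restriction of homomorphisms to a fixed open subgroup has bounded fibers, so we may replace $L$ by a fixed finite separable extension. After a constant field extension, $L$ is a tame extension of a rational function field (\cite{Ful} for odd $p$, \cite{SY} for $p=2$). Inducing to a wreath product, we reduce to $L=K$.

Put $m=|\cG|$, and let $m'$ be its prime-to-$p$ part. Pulling back along $x\mapsto x^{m'}$ makes all our homomorphisms $\phi$ unramified at $\infty$. These operations change $n$ by at most a bounded factor. We now regard $S$ as a set of exactly $n$ points of $\A^1(\Fqbar)$, and put $f=\prod_{a\in S}(x-a)$. The count is finite for each $S$, so we may take $n$ large.

Fix $\eta>0$, and suppose that there are at least $e^{\eta n}$ homomorphisms for arbitrarily large $n$. Extend the constant field so that every $\phi$ is trivial on $G_\infty$, so that $q>m$, and so that $(1-1/q)^{m^2}\geq e^{-\eta/8}$. Choose $0<\epsilon<1$ with $q^{m\epsilon}\leq e^{\eta/8}$. The integer $d$ will be chosen at the end in terms of $m,q,\eta,\epsilon$, and $n$ is large in terms of $d$.

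At the cost of a factor $m^{O(n/\log n)}$, we may assume that the ramification index $e_a$ at each $a\in S$ does not depend on $\phi$.

\emph{Step 2: a vector for each cover.} Embed $\cG$ in $\GL_m(\F_p)$ by the regular representation. Let $\Gamma_\phi$ be the set of vectors $s\in(K^{\mathrm{sep}})^m$ that are integral over $\F_q[x]$ and satisfy $\sigma s=\phi(\sigma)^{-1}s$ for all $\sigma\in G_K$. By Galois descent it is a free $\F_q[x]$-module of rank $m$. It lies in $K_\infty^m$ and spans it.

At $a\in S$, with $t=x-a$, the $\Fqbar[[t]]$-span of $\Gamma_\phi$ in the field of Puiseux series is
\begin{equation}\label{eq:lattice}
U_\gamma\diag(t^{\alpha_i})\,\Fqbar[[t]]^m.
\end{equation}
Here $U_\gamma\in\GL_m(\Fqbar)$ and $\alpha_i\in[0,1)\cap\frac1{m'}\Z$ depend only on the image $\gamma\in\cG$ of a fixed generator of inertia. The sum of the $\alpha_i$ is $\delta_a=\frac m2(1-1/e_a)$. Hence the determinant of a basis of $\Gamma_\phi$ has degree $\Delta=\sum_a\delta_a\leq mn$, where $\deg=-\ord_\infty$.

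An $\cO_\infty$-lattice $B\subset K_\infty^m$ and $\Gamma_\phi$ together define a vector bundle $\bigoplus\cO(b_i)$ on $\P^1$. It has degree $\deg\det B-\Delta$, and its space of sections is $\Gamma_\phi\cap B$. There are no nonzero sections when $B=x^{-1}\cO_\infty^m$, since a section would be integral and would vanish at every place above $\infty$. So for $B=\cO_\infty^m$ all $b_i$ lie in $[-\Delta,0]$. For $B_0=x^\Delta\cO_\infty^m$ they are therefore nonnegative, with sum $(m-1)\Delta\leq m^2n$.

Suppose the $b_i$ are nonnegative and not all zero, and pass to a random sublattice of index $q$. The $b_i$ stay nonnegative unless the corresponding hyperplane contains the fiber of $\bigoplus_{b_i>0}\cO(b_i)$, which has probability at most $1/q$. Repeating this $(m-1)\Delta$ times, we find one lattice $B\subset B_0$ with $\deg\det B=\Delta$ for which the bundle is trivial for a proportion at least $e^{-\eta n/8}$ of the $\phi$.

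For each such $\phi$, the space $\Gamma_\phi\cap B$ contains a basis of $K_\infty^m$. As $q>m$, it contains a vector $s_\phi$ with trivial stabilizer in $\cG$. This vector determines $\phi$. Choose an integer $w\in[\epsilon n/2,\epsilon n]$ divisible by $p^d$. By the pigeonhole principle there are $s_0\in B$ and a set $\Omega$ of these homomorphisms with
\[
|\Omega|\geq e^{\eta n/2},\qquad s_\phi\in s_0+x^{-w}B\quad(\phi\in\Omega).
\]

\emph{Step 3: interpolation.} Put $J(s)=(f^jD_x^js_i)_{i,j}$. For $s\in\Gamma_\phi$ its coordinates are integral over $\F_q[x]$. Let $C$ be a large constant depending only on $m$, and put
\[
e_0=\lceil(n-1)\bar o+m\Delta Hu+Cnu\rceil.
\]
Consider the polynomials
\[
Q=\sum_{y^c\in\cM}q_c(x)y^c,\qquad q_c\in\Fqbar[x],\quad\deg q_c\leq e_0-(n-1)o(c)-\Delta|c|.
\]
We impose two kinds of conditions. For each $a\in S$ and each $\gamma\in\cG$ of order $e_a$, we require
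\begin{equation}\label{eq:finite}
\ord_aQ(J(s))\geq\bar o+\delta_aHu\qquad\text{for all $s$ in \eqref{eq:lattice}}.
\end{equation}
Let $Z=n\bar o+\Delta Hu$ be the sum of these lower bounds over $a\in S$. Write $\overline B$ for the $\Fqbar[[1/x]]$-span of $B$. For each $\gamma\in\cG$ we also require
\begin{equation}\label{eq:infinite}
\deg Q(J(s))\leq Z+2Cnu-mwHu\qquad\text{for all }s\in\gamma(s_0+x^{d-w}\overline B).
\end{equation}

Both requirements follow from $O_m(nu|\cM|)$ linear conditions in total, with a constant independent of $C$. For \eqref{eq:finite} this is Lemma~\ref{lem:local}, since $f/(x-a)$ is a unit at $a$.

For \eqref{eq:infinite}, put $t=1/x$. The polynomial $t^{e_0}Q$ has integral coefficients in the variables $t^{\Delta+(n-1)j}y_{ij}$. The values of these variables at $J(s)$ are obtained from the $t^jD_t^j(t^\Delta s_i)$ by an invertible integral triangular transformation. Indeed $t^nf$ is a unit, and the operators $t^\Delta x^jD_x^jt^{-\Delta}$ and $t^jD_t^j$ multiply $t^k$ by $\binom{\Delta-k}j$ and $\binom kj$ respectively. Apply Lemma~\ref{lem:local} to $t^\Delta s$, with $\alpha=(m-1)\Delta+m(w-d)=O_m(n)$. It gives $\deg Q(J(s))\leq e_0-\bar o-\alpha Hu$, which implies \eqref{eq:infinite} for large $n$.

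Let $n_c$ be the number of coefficients of $q_c$. By \eqref{eq:variance}, the mean square of $n_c-Cnu$ is $O_m(n^2u^2)$. So for large $C$ we have $\sum n_c^2\leq(2Cnu)^2|\cM|$, and the space $\mathcal V$ of solutions has dimension at least $\frac12Cnu|\cM|$. Order the variables by increasing $j$, and order the monomials as in Lemma~\ref{lem:mult}. The dimension of $\mathcal V$ is at most the sum of $n_c$ over the leading monomials of its elements. By Cauchy--Schwarz,
\begin{equation}\label{eq:leading}
\text{at least $|\cM|/16$ monomials are leading monomials of elements of $\mathcal V$.}
\end{equation}

\emph{Step 4: high multiplicity.} We claim that every $Q\in\mathcal V$ has multiplicity at least
\[
\mu_0=mHu-4Cu/\epsilon
\]
at $J(s_\phi)$ for every $\phi\in\Omega$. Let $\xi$ lie in the $\Fqbar$-span of $\Gamma_\phi\cap x^dB$, and expand
\[
Q\big(J(s_\phi)+\tau J(\xi)\big)=\sum_\mu F_\mu\tau^\mu.
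\]
The $F_\mu$ are integral over $\Fqbar[x]$. Apply \eqref{eq:finite} to $s_\phi+\tau\xi$ for all $\tau\in\Fqbar$. This shows that each $F_\mu$ has order at least $\bar o+\delta_aHu$ at every place above $a\in S$.

Since $p^d\mid w$, we have $J(x^{-w}\xi)=x^{-w}J(\xi)$. Apply \eqref{eq:infinite} to the conjugates of $s_\phi+\tau x^{-w}\xi$. This shows that every conjugate of $F_\mu$ has degree at most $Z+2Cnu-(mHu-\mu)w$. For $\mu<\mu_0$ this is less than $Z$, so $F_\mu=0$ by the product formula.

We may take $\xi$ to be any $\Fqbar$-combination of the vectors $x^js$, with $j<d$ and $s$ in a basis of $\Gamma_\phi\cap B$. The $md$ vectors $J(x^js)$ are linearly independent over $\overline K$. As $\Fqbar$ is infinite, the homogeneous parts of $Q$ at $J(s_\phi)$ of degree less than $\mu_0$ vanish identically. This proves the claim.

\emph{Step 5: the locus of high multiplicity is large.} Over $\Fqbar(x)$, the locus where all $Q\in\mathcal V$ have multiplicity at least $\mu_0$ is cut out by polynomials of degree at most $N$. By B\'ezout's inequality it has an irreducible component $Y$ of degree $O(1)$ containing $J(s_\phi)$ for $\gg|\Omega|$ elements $\phi\in\Omega$. In this step the implied constants depend on $m$ and $d$. For $1\leq j\leq d$, let $Y_j$ be the closure of the projection of $Y$ to the first $mj$ coordinates. It also has degree $O(1)$.

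Choose $a\in\Fqbar\setminus S$ of degree $k=\lfloor m^3n/j\rfloor+1$ over $\F_q$, and a place of $K^{\mathrm{sep}}$ above it. The Taylor coefficients of $s_\phi$ at $a$ lie in $\F_{q^{km}}$, and the first $j$ of them determine $\phi$. To see this, note that a nonzero coordinate of $s_\phi-s_{\phi'}$ has degree at most $m^2$ over $K$. Its norm is a nonzero polynomial of degree at most $m^2\Delta<jk$, so it cannot vanish to order $j$ at $a$.

Thus the reduction of $Y_j$ at $a$ has $\gg e^{\eta n/2}$ points with coordinates in $\F_{q^{km}}$. It has degree $O(1)$, so it has $O(q^{km\dim Y_j})$ such points. For large $n$ we conclude that
\[
\dim Y_j\geq\theta j\quad(1\leq j\leq d),\qquad\theta=\frac\eta{5m^4\log q}.
\]

\emph{Step 6: conclusion.} Apply Lemma~\ref{lem:mult} at the generic point of $Y$. The set $I$ contains $\dim Y_j$ of the first $mj$ variables, so partial summation gives $\sum_{(i,j)\in I}1/(j+1)\geq\theta H$. Every leading monomial in \eqref{eq:leading} satisfies $\sum_{(i,j)\notin I}c_{ij}\geq\mu_0$, whereas $u\sum_{(i,j)\notin I}1/(j+1)\leq(m-\theta)Hu$. If $\theta H>4C/\epsilon$, then \eqref{eq:variance} and Chebyshev's inequality give
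\[
\frac1{16}\leq\frac{4m}{(\theta H-4C/\epsilon)^2}.
\]
None of $m,\theta,C,\epsilon$ depends on $d$, so this is false once $d$ is large enough.
\end{proof}

\subsection{Selmer groups in a family of twists}\label{sec:selmer}

Fix an admissible triple $(r,\ell,\rho)$, and write $r=\ell^br'$ with $\ell\nmid r'$. Put $\cO=W[\mu_r]$, and let $\zeta\in\cO$ be a root of unity of order $\ell^b$. Then $\lambda=\zeta-1$ is a uniformizer. Write $\F$ for the residue field and $\Tr:\F\to\F_\ell$ for the trace, and put $e_\ell(t)=e^{2\pi it/\ell}$.

Let $\chi_0$ be a character with $\chi_0^r=1$ and conductor of degree at most $n$. We assume that
\begin{equation}\label{eq:star}
\text{$\chi_0$ has a component of order $r$ at a prime where $\rho$ is unramified.}
\end{equation}
Let $T$ be $\cO^h$ with the action $\rho\otimes\chi_0$, and put $\Tbar=T/\lambda T$. Inertia at the prime in \eqref{eq:star} acts on $\Tbar$ through the full group of scalars $\mu_{r'}$. Together with (A1) and (A2), this has two consequences. First, the image of $G_K$ spans $\End_\F(\Tbar)$ over $\F_\ell$, so $\Tbar$ is a simple $\F_\ell[G_K]$-module with endomorphism field $\F$. Second, some $g_0\in G_K$ fixes $\mu_\ell$ and acts on $\Tbar$ as a scalar different from $1$.

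Let $\Sigma$ consist of $\infty$ and the places ramified in $\rho$ or $\chi_0$. Call a prime $P\notin\Sigma$ \emph{good} if $|P|\equiv1\bmod\ell^b$ and $\Frob_P$ fixes no nonzero vector of $\Tbar$.

\begin{proposition}\label{prop:twists}
Fix $\epsilon>0$ and an even integer $k\geq2$. The following holds for all large $n$, uniformly in $\chi_0$. Let $d_1,\dots,d_k\in[\epsilon n,n]$ be distinct, and suppose that at least a proportion $\epsilon$ of the primes of each degree $d_i$ are good. Choose, uniformly and independently, a good prime $P_i$ of degree $d_i$ and a character $\eta_i$ of order $\ell^b$ modulo $P_i$. Then $\chi_0\eta_1\cdots\eta_k$ is exceptional with probability at most $2\ell^{-k/2}$.
\end{proposition}

The proof takes up the rest of this subsection. For an isomorphism $\iota_i:\mu_{\ell^b}(\Fqbar)\to\mu_{\ell^b}(\cO)$ and an element $a$ of degree $d_i$ over $\F_q$, put
\[
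\eta_a(f)=\iota_i\big(f(a)^{(q^{d_i}-1)/\ell^b}\big).
\]
This is a character modulo the minimal polynomial $P_a$ of $a$. Each $\eta_i$ arises from exactly $d_i$ pairs $(a,\iota_i)$, so we may fix the $\iota_i$ and choose the elements $a$ at random.

Divide the $a$ for which $P_a$ is good into classes according to the values $\eta_a(v)$ at the primes $v\in\Sigma$. There are $e^{o(n)}$ classes, so those with fewer than $q^{0.9d_i}$ elements have total probability $o(1)$. It is thus enough to work on a product
\[
\cA=\cA_1\times\dots\times\cA_k
\]
of classes with $|\cA_i|\geq q^{0.9d_i}$. Let $S'$ be the set of primes $P_a$ with $a\in\bigcup\cA_i$, and put $G=G_{K,\Sigma\cup S'}$.

\subsubsection*{A matrix of functions}
Let $\Lambda$ be the ring of functions $\cA\to\cO$ of the form
\begin{equation}\label{eq:Lambda}
\ba\longmapsto\sum_{I\subset\{1,\dots,k\}}\lambda^{|I|}f_I(\ba),
\end{equation}
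where $f_I:\cA\to\cO$ depends only on the coordinates $a_i$ with $i\in I$. Each such function is constant modulo $\lambda$, so $\Lambda$ is a finite local $\cO$-algebra with residue field $\F$. The characters $\prod\eta_{a_i}$ combine into a single character $\Psi:G\to\Lambda^\times$. For a finite $\Lambda$-module $N$, let $T_N=T\otimes_\cO N$, with $G$ acting on $N$ through $\Psi$.

For $v\in S'$, neither $\Tbar$ nor its Tate dual has $G_v$-invariants. Local duality, the Euler characteristic formula and d\'evissage give
\begin{equation}\label{eq:acyclic}
H^i(G_v,T_N)=0\qquad(v\in S',\ i\geq0).
\end{equation}

For $v\in\Sigma$, the choice of the classes makes $\Psi|_{G_v}$ take values in $\cO^\times$. Let $T_v$ be the twist of $T$ by this character. By (A3), the groups $H^i(G_v,T_v)$ are finite. So $U_v=[T_v\to Z^1(G_v,T_v)]$ consists of two free $\cO$-modules of the same rank. It is a subcomplex of the continuous cochains $C(G_v,T_v)$, and the quotient is torsion-free. Following Nekov\'a\v r \cite{Nek}, put
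\[
\widetilde C(N)=\Cone\Big(C(G,T_N)\to\bigoplus_{v\in\Sigma}\big(C(G_v,T_v)/U_v\big)\otimes_\cO N\Big)[-1].
\]
This is an exact functor of $N$. Write $\tH^i(N)$ for its cohomology. The group $\tH^1(N)$ consists of the classes in $H^1(G,T_N)$ that lie in $\mathcal L_v=H^1(U_v\otimes N)\subset H^1(G_v,T_N)$ for all $v\in\Sigma$.

We use Poitou--Tate duality in the following form (see \cite[Theorem I.4.10]{Milne} and \cite[\S6.3]{Nek}). Let $N$ be killed by $\ell$, and put $T_N^*=\Hom(T_N,\mu_\ell)$. Let $\Sel^*(N)$ be the group of classes in $H^1(G,T_N^*)$ orthogonal to every $\mathcal L_v$. Since $T_N$ and $T_N^*$ have no $G$-invariants, $\tH^i(N)=0$ for $i\neq1,2$, and there is a functorial perfect pairing
\[
\tH^2(N)\times\Sel^*(N)\to\F_\ell.
\]
It is computed as follows. A class $Y\in\Sel^*(N)$ defines an extension $0\to\mu_\ell\to E\to T_N\to0$. Represent a class in $\tH^2(N)$ by a $2$-cocycle $c$ and local cochains $c_v$ with $dc_v=c|_{G_v}$ for $v\in\Sigma$. Choose such $c_v$ for $v\in S'$ too, using \eqref{eq:acyclic}. Lift $c$ to a cocycle $\tilde c$ and each $c_v$ to a cochain $\tilde c_v$, with values in $E$. The pairing is
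\begin{equation}\label{eq:pairing}
\sum_{v\in\Sigma\cup S'}\inv_v\big(\tilde c|_{G_v}-d\tilde c_v\big),
\end{equation}
where we identify $\frac1\ell\Z/\Z$ with $\F_\ell$.

\begin{lemma}\label{lem:matrix}
There are an integer $R=o(n)$ and an $R\times R$ matrix $M$ with entries in the maximal ideal of $\Lambda$ such that
\[
\tH^1(N)=\ker(M:N^R\to N^R),\qquad\tH^2(N)=\coker(M:N^R\to N^R)
\]
for all finite $N$ killed by $\lambda^{k+1}$. These identifications are functorial and compatible with connecting maps.
\end{lemma}

\begin{proof}
Put $\Lambda'=\Lambda/\lambda^{k+1}\Lambda$. By exactness, $\widetilde C(N)=\widetilde C(\Lambda')\otimes_{\Lambda'}N$, and the terms of $\widetilde C(\Lambda')$ are flat. As $\Lambda'$ is Artinian and local, they are free, and the complex is homotopy equivalent to a minimal one whose term in degree $i$ has rank $\dim_\F\tH^i(\F)$.

For $N=\F$ we have $|\mathcal L_v|=|H^0(G_v,\Tbar)|$, because the two terms of $U_v$ have equal rank. The Greenberg--Wiles formula then gives $|\tH^1(\F)|=|\Sel^*(\F)|=|\tH^2(\F)|$. So the minimal complex is given by a square matrix, and we let $M$ be any lift of it to $\Lambda$.

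By \eqref{eq:acyclic}, its size $R$ is at most $\dim H^1(G_{K,\Sigma},\Tbar)$. Let $L$ be the field cut out by $\bar\rho$. Restriction to $L$ has bounded kernel on this group. A cocycle over $L$ gives a homomorphism to $\F^h\rtimes\mu_{r'}$, a group of order prime to $p$. Proposition~\ref{prop:covers} therefore gives $R=o(n)$.
\end{proof}

\subsubsection*{Degenerate pairs}
A vector $\bx\in\F^R$ gives a class $X_\bx\in\tH^1(\F)$. A vector $\by\in\F^R$ gives the functional $\mathbf w\mapsto\Tr(\by^t\mathbf w)$ on $\tH^2(\F)$, and hence a class $Y_\by\in\Sel^*(\F)$.

Let $G_0$ be the kernel of the action on $\Tbar$ of the closed commutator subgroup of $G$. The element $g_0$ is central in $G/G_0$ and has no fixed vectors on $\Tbar$ or $\Tbar^*$. So the cohomology of $G/G_0$ with these coefficients vanishes. Thus $X_\bx$ and $Y_\by$ are determined by their restrictions to $G_0$, which are $G$-equivariant homomorphisms. Call $(\bx,\by)$ \emph{$j$-degenerate} if
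\[
B_j(g,g')=\langle X_\bx(g),Y_\by(g')\rangle+(-1)^j\langle X_\bx(g'),Y_\by(g)\rangle
\]
vanishes for all $g,g'\in G_0$. Here and below we write $\mu_\ell$ additively. Let $\delta_j(\bx)$ be the number of $\by$ for which $(\bx,\by)$ is $j$-degenerate.

\begin{lemma}\label{lem:degenerate}
If $\bx\neq0$, then $\delta_j(\bx)\delta_{j+1}(\bx)\leq|\F|$.
\end{lemma}

\begin{proof}
As $\Tbar$ is simple, $X_\bx:G_0\to\Tbar$ is surjective. If $B_j=0$, taking $g'\in\ker X_\bx$ shows that $Y_\by$ factors through $X_\bx$. So $Y_\by$ is determined by a $G$-invariant bilinear form $\Tbar\times\Tbar\to\mu_\ell$. This form is symmetric for odd $j$ and antisymmetric for even $j$. There are at most $|\F|$ invariant forms, by Schur's lemma. Since $\ell$ is odd, the two subgroups meet only in $0$.
\end{proof}

\subsubsection*{Cancellation}
The next estimate is the heart of the argument.

\begin{lemma}\label{lem:cancel}
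Let $1\leq j\leq k$, and let $\bx,\by\in\cO^R$ reduce to a pair that is not $j$-degenerate. For large $n$,
\[
\Big|\E_{\ba\in\cA}\,\mathbf 1\big[M(\ba)\bx\equiv0\bmod\lambda^j\big]\;e_\ell\big(\Tr(\lambda^{-j}\by^tM(\ba)\bx\bmod\lambda)\big)\Big|\leq q^{-\epsilon n/2^{k+2}}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: Cauchy--Schwarz.} Fix $a_{j+1},\dots,a_k$, and write $M=\sum_{I\subset\{1,\dots,j\}}\lambda^{|I|}M_I$ as in \eqref{eq:Lambda}. Choose an additive character $\psi$ of $\cO/\lambda^{j+1}$ with $\psi(\lambda^jt)=e_\ell(\Tr\bar t)$.

Partition $\cA_1\times\dots\times\cA_j$ into cells according to the following values modulo $\lambda^k$: the vectors $M_I\bx$ for proper subsets $I$ of $\{1,\dots,j\}$, and the vectors $\by^tM_I$ for $j\notin I$. There are $e^{O(R)}=e^{o(n)}$ cells. The set where $M\bx\equiv0\bmod\lambda^j$ is a union of cells.

The indicator function of a cell has the form $\mathbf 1_{\mathcal C}(a_1,\dots,a_{j-1})\prod_{i<j}F_i$. Here $\mathcal C$ records the conditions with $j\notin I$, and $F_i$ is an indicator function independent of $a_i$. Applying Cauchy--Schwarz once for each $i<j$ removes the $F_i$ and replaces $a_i$ by a pair $a_i,a_i'$. So the $2^{j-1}$th power of the absolute value of the contribution of the cell is at most
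\begin{equation}\label{eq:cube}
\E_{(a_i,a_i')_{i<j}}\,\mathbf 1\Big[\prod_{i<j}\{a_i,a_i'\}\subset\mathcal C\Big]\;\big|\E_{a\in\cA_j}\varphi(a)\big|.
\end{equation}
Here $\varphi(a)$ is $\psi$ of the alternating sum of $\by^tM\bx$ over $\prod_{i<j}\{a_i,a_i'\}\times\{a\}$.

The probability that $P_{a_i}=P_{a_i'}$ for some $i$ is $O(nq^{-0.9\epsilon n})$. Fix a cube in $\mathcal C$ for which this does not happen. We will prove that
\begin{equation}\label{eq:goal}
\sum_{a\in\cA_j}\varphi(a)\ll nq^{d_j/2}.
\end{equation}
Then \eqref{eq:cube} is at most $q^{-\epsilon n/3}$, and summing over the cells proves the lemma.

\emph{Step 2: a connecting map.} Take distinct $a_j,a_j'\in\cA_j$. Restriction to $\prod_{i\leq j}\{a_i,a_i'\}$ maps $\Lambda$ onto $\cO[z_1,\dots,z_j]/(z_i^2-\lambda z_i)$, where $z_i$ is $\lambda$ times the indicator function of $a_i'$. Reducing modulo $\lambda$ gives
\[
N'=\F[z_1,\dots,z_j]/(z_1^2,\dots,z_j^2),\qquad N=N'/z_jN'.
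\]
The map $\Lambda\to N$ kills the terms of \eqref{eq:Lambda} with $j\in I$, so it does not depend on $a_j,a_j'$. Define $\log:\mu_{\ell^b}(\cO)\to\F_\ell$ by $\log\zeta^t=t$. Then $\Psi$ acts on $N'$ by
\[
\prod_{i\leq j}(1+z_i\nu_i),\qquad\nu_i=\log\eta_{a_i'}-\log\eta_{a_i}.
\]
Each $\nu_i$ vanishes on $G_v$ for $v\in\Sigma$. Put $z=z_1\cdots z_{j-1}$, and let $\tr:N\to\F_\ell$ be the trace of the coefficient of $z$.

Because the cube lies in $\mathcal C$, both $M\bx$ and $\by^tM$ vanish in $N^R$. So $\bx$ defines a class $X\in\tH^1(N)$, and the functional $\mathbf w\mapsto\tr(\by^t\mathbf w)$ on $\tH^2(N)$ defines a class $Y\in\Sel^*(N)$. These classes do not depend on $a_j,a_j'$. By functoriality, $X$ reduces to $X_\bx$, and $Y$ restricts to $Y_\by$ along $\F\cong zN\subset N$.

In $(N')^R$ we have $M\bx=z_j\mathbf w$, where $\mathbf w\in N^R$ represents the image of $X$ under the connecting map of
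\[
0\to N\xrightarrow{z_j}N'\to N\to0.
\]
The alternating sum of a function over the $j$-dimensional cube is $\lambda^j$ times its coefficient of $z_1\cdots z_j$. Hence
\[
\varphi(a_j')/\varphi(a_j)=e_\ell\big(\tr(\by^t\mathbf w)\big).
\]
On cochains, the connecting map sends $X$ to the class with $c=\nu_j\cup X$ and $c_v=0$ for $v\in\Sigma$. So $\tr(\by^t\mathbf w)$ is the pairing of this class with $Y$.

\emph{Step 3: a function of Frobenius.} Let $S_0=\Sigma\cup\{P_{a_i},P_{a_i'}:i<j\}$. By \eqref{eq:acyclic}, the classes $X$ and $Y$ come from $G_{K,S_0}$. Let $E$ be the extension defined by $Y$. The class $X\cup Y\in H^2(G_{K,S_0},\mu_\ell)$ is locally trivial everywhere. It is therefore zero, since the ring of $S_0$-integers is principal. So $X$ lifts to a cocycle $\widetilde X:G_{K,S_0}\to E$.

For $v\in S'$, \eqref{eq:acyclic} lets us write $\widetilde X|_{G_v}=\kappa_v+dm_v$ with $\kappa_v\in Z^1(G_v,\mu_\ell)$ and $m_v\in E$. In \eqref{eq:pairing}, take $\tilde c=\nu_j\cup\widetilde X$. Take $\tilde c_v=0$ for $v\in\Sigma$ and $\tilde c_v=-\nu_j\cup m_v$ for $v\in S'$. This gives
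\[
\tr(\by^t\mathbf w)=\omega(a_j')-\omega(a_j),\qquad\omega(a)=\sum_{v\in S'}\inv_v(\log\eta_a\cup\kappa_v).
\]
Thus $\varphi(a)$ is a constant multiple of $e_\ell(\omega(a))$.

We evaluate the terms of $\omega(a)$. If $v\notin S_0$ and $v\neq P_a$, both factors are unramified and the term is zero. If $v\in S_0\cap S'$, the term is $\log\eta_a(v)$ times a constant independent of $a$.

To describe the term at $P_a$, let $G_1\subset G_{K,S_0}$ be the subgroup fixing $\F_{q^{d_j}}$. If $\sigma\in G_1$ fixes no nonzero vector of $\Tbar$, then $E/(\sigma-1)E=\mu_\ell$. Let $\beta(\sigma)\in\mu_\ell$ be the image of $\widetilde X(\sigma)$. This is invariant under conjugation in $G_1$.

Choose the decomposition group at $P_a$ to lie over the point $x=a$, and let $\Frob_a\in G_1$ be its Frobenius. Then $\kappa_{P_a}$ is unramified and takes the value $\beta(\Frob_a)$ on $\Frob_a$. It is the Kummer class of any $t\in\F_{q^{d_j}}^\times$ for which $t^{(q^{d_j}-1)/\ell}$ equals this value. By local reciprocity the term is $\pm\log\iota_j(t^{(q^{d_j}-1)/\ell^b})$. This equals $\jmath(\beta(\Frob_a))$ for an isomorphism $\jmath:\mu_\ell\to\F_\ell$ independent of $a$.

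Put $\Phi(\sigma)=e_\ell(\jmath\beta(\sigma))$ where $\beta$ is defined, and $\Phi(\sigma)=0$ elsewhere. This is a class function on the image of $G_1$ in the group of affine transformations of $E$, where $\sigma$ acts by $e\mapsto\sigma e+\widetilde X(\sigma)$. That image has bounded order.

For a prime $v\in S_0$, the number $\eta_a(v)$ is the value at $\Frob_a$ of a Kummer character of $G_1$. We detect the conditions defining $\cA_j$ by averaging over such characters. There are $O(q^{d_j/2})$ elements of $\F_{q^{d_j}}$ of smaller degree. So \eqref{eq:goal} follows if
\begin{equation}\label{eq:weil}
\sum_{a\in\F_{q^{d_j}},\ P_a\notin S_0}\Phi(\Frob_a)\,\xi(\Frob_a)\ll nq^{d_j/2}
\end{equation}
for every character $\xi$ of $G_1$ of order dividing $\ell^b$.

\emph{Step 4: a central commutator.} The group $G_0$ acts trivially on $T_N$ and $\mu_\ell$, so $X$ and $Y$ restrict to equivariant homomorphisms on it. For $i<j$, choose $\tau_i$ in the inertia group at $P_{a_i'}$ with $\eta_{a_i'}(\tau_i)=\zeta$. It acts by $1+z_i$ on $T_N$ and by $1-z_i$ on $T_N^*$.

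Choose $g,g'\in G_0$ with $B_j(g,g')\neq0$, and put $g''=[\tau_1,[\dots,[\tau_{j-1},g]\dots]]$. Then
\[
X(g'')=zX(g),\qquad Y(g'')=(-1)^{j-1}zY(g).
\]
The commutator $\gamma=[g',g'']$ acts trivially on $E$, and
\[
\widetilde X(\gamma)=\pm\big(\langle X(g''),Y(g')\rangle-\langle X(g'),Y(g'')\rangle\big)=\pm B_j(g,g')\neq0.
\]
As an affine transformation, $\gamma$ is therefore a translation by a nonzero element of $\mu_\ell$, and it is central in the image of $G_1$. We have $\Phi(\gamma\sigma)=e_\ell(\jmath\widetilde X(\gamma))\Phi(\sigma)$. So $\Phi$ is a bounded combination of irreducible characters of representations in which $\gamma$ acts as a scalar different from $1$.

The elements of $G_0$ fix $\Fqbar$. Hence $\gamma$ lies in the geometric fundamental group and $\xi(\gamma)=1$. The twists of our representations by $\xi$ thus have no geometric invariants. They have bounded dimension. Their conductors have degree $O(n)$, because they become tame over the fixed field cut out by $\bar\rho$. Weil's Riemann hypothesis now gives \eqref{eq:weil}.
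\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:twists}]
Write $Q=|\F|$. Call $\bx\in(\cO/\lambda^{k+1})^R$ \emph{primitive} if it is nonzero modulo $\lambda$. For such $\bx$, let $p_j(\bx)$ be the proportion of $\ba\in\cA$ with $M(\ba)\bx\equiv0\bmod\lambda^j$. Then $p_1(\bx)=1$. Orthogonality in $\by\in\F^R$ and Lemma~\ref{lem:cancel} give
\begin{equation}\label{eq:recursion}
p_{j+1}(\bx)\leq Q^{-R}\delta_j(\bx)\,p_j(\bx)+q^{-\epsilon n/2^{k+2}}\qquad(1\leq j\leq k).
\end{equation}
By Lemma~\ref{lem:degenerate}, $p_{k+1}(\bx)\leq Q^{-kR+k/2}+kq^{-\epsilon n/2^{k+2}}$. There are at most $Q^{(k+1)R}=e^{o(n)}$ vectors $\bx$. So the mean number of primitive vectors in the kernel of $M(\ba)$ modulo $\lambda^{k+1}$ is at most $Q^{R+k/2}+o(1)$.

Suppose that $\chi_0\prod\eta_{a_i}$ is exceptional. Then $H^1(G,T\otimes\prod\eta_{a_i})$ contains a class not divisible by $\lambda$. Its reduction lies in $\tH^1(\cO/\lambda^{k+1})$, where $\Lambda$ acts by evaluation at $\ba$, and it has nonzero image in $\tH^1(\F)$. So the kernel of $M(\ba)$ contains a primitive vector $\bx$.

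Since $M(\ba)\equiv0\bmod\lambda$, the kernel then contains $t\bx+\lambda^k\bx'$ for every unit $t$ and every $\bx'$. These are $(Q-1)Q^{k-1+R}$ primitive vectors. The proportion of exceptional $\ba$ is therefore at most
\[
\frac Q{Q-1}\,Q^{-k/2}+o(1)\leq\frac32\,\ell^{-k/2}+o(1).\qedhere
\]
\end{proof}

\subsection{Decomposing the family of characters}

It remains to cut $\cX_{\tilde r}(n)$ into families to which Proposition~\ref{prop:twists} applies. Let $\cY(n)$ be the set of all primitive $\chi$ with $\chi^{\tilde r}=1$ and conductor of degree at most $n$. The implied constants in the next lemma depend only on $q$ and $\tilde r$.

\begin{lemma}\label{lem:anatomy}
\leavevmode
\begin{enumerate}
\item Let $\mathcal E\subset\cY(n)$ be a set of characters $\chi_P$ of prime conductor, and put $\sigma=\sum_{\chi_P\in\mathcal E}|P|^{-1}$. The proportion of $\chi\in\cY(n)$ with fewer than $k$ components in $\mathcal E$ is $O(2^ke^{-\sigma/2})$.
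\item The proportion of $\chi\in\cY(n)$ whose conductor has two prime factors of the same degree $d\geq\epsilon n$ is $O(\epsilon^{-2}n^{-1}\log n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w$ be a multiplicative function supported on monic squarefree polynomials, with $0\leq w(P)\leq\tilde r$. Put $\Pi(w)=\prod_{\deg P\leq n}(1+w(P)/|P|)$. The identity $\deg f=\sum_{P\mid f}\deg P$ gives $m\sum_{\deg f=m}w(f)\leq\tilde rq^m\Pi(w)$ for $m\leq n$. Hence
\begin{equation}\label{eq:upper}
\sum_{\deg f\leq m}w(f)\ll\frac{q^m}{m+1}\Pi(w)\qquad(0\leq m\leq n).
\end{equation}

The set $\cY(n)$ is counted by $w_0(P)=\gcd(\tilde r,|P|-1)-1$, and we claim that $|\cY(n)|\gg q^n\Pi(w_0)/n$. Give mass $w_0(f)/|f|$ to each $f$ whose prime factors have degree at most $n/(6\tilde r)$. The total mass is $\gg\Pi(w_0)$ and the mean degree is at most $n/6$. So at least half of the mass has degree at most $n/3$. Multiply each such $f$ by a prime whose degree is the largest $d\leq n-\deg f$ with $q^d\equiv1\bmod\tilde r$. There are $\gg q^n/(n|f|)$ such primes, and the claim follows.

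For (1), give each component in $\mathcal E$ the weight $\frac12$ and apply \eqref{eq:upper}. For (2), the number of characters in question is
\[
\ll\sum_{\epsilon n\leq d\leq n/2}\frac{q^{2d}}{d^2}\cdot\frac{q^{n-2d}\,\Pi(w_0)}{n-2d+1}\ll\frac{q^n\Pi(w_0)\log n}{\epsilon^2n^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\epsilon>0$ be small. By Lemma~\ref{lem:anatomy}, a proportion $1-o(1)$ of $\chi\in\cY(n)$ have the following two properties. There is a component of order $\tilde r$ at a prime of degree less than $\epsilon n$ where $\rho$ is unramified. And no two prime factors of the conductor have the same degree $d\geq\epsilon n$. We consider only these $\chi$, all of which lie in $\cX_{\tilde r}(n)$.

Let $\ell^{\tilde b}$ be the exact power of $\ell$ dividing $\tilde r$. Let $L$ be the field cut out by $\bar\rho$ and $\mu_{\ell^{\tilde b}}$, with constant field $\F_{q^m}$. If $r'>1$, put $g=1$. If $r'=1$, let $g\in\Gal(L/K)$ be the $\ell^{\tilde b}$th power of an element as in (A2). Let $d_0\in\Z/m\Z$ be the degree of $g$.

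Call a component $\chi_P$ \emph{movable} if it has order $\ell^{\tilde b}$, $\deg P\geq\epsilon n$, and $\deg P\equiv d_0\bmod m$. Condition on the product $\chi_1$ of the other components and on the degrees of the movable ones. The movable components are then independent and uniformly distributed. Their $j$th powers are uniformly distributed characters of order $\ell^b$, so they do not affect $\Tbar=\bar\rho\otimes\bar\chi_1^j$. The character $\chi_1^j$ satisfies \eqref{eq:star}.

A prime of one of these degrees is good if its Frobenius in $\Gal(L/K)$ is $g$ and, when $r'>1$, if also $\bar\chi_1^j(P)\neq1$. The extension of $L$ cut out by $\bar\chi_1^j$ is totally ramified of degree $r'$ at some place. It therefore has constant field $\F_{q^m}$, and its genus is $O(n)$. By the effective Chebotarev theorem, each movable prime is good with probability at least $c$ for large $n$, where $c>0$ does not depend on $\epsilon$.

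Now fix an even $k$. Choose $k_1$ so that $k_1$ independent trials, each with success probability at least $c$, give at least $k$ successes with probability at least $1-1/k$. The set $\mathcal E$ of possible movable components has $\sigma\gg\log(1/\epsilon)$ for large $n$. So we may choose $\epsilon<c$ such that all but a proportion $1/k$ of the $\chi$ have at least $k_1$ movable components.

Outside a proportion $2/k+o(1)$, there are thus at least $k$ good movable primes. Select the $k$ of smallest degree, and condition on their degrees and on all the other components. We are now in the situation of Proposition~\ref{prop:twists}, with $\chi_0$ the $j$th power of the product of the other components. Hence $\chi^j$ is exceptional for a proportion at most $2/k+2\ell^{-k/2}+o(1)$. Letting $k\to\infty$ proves the theorem.
\end{proof}

\section{Application to nonvanishing of $L$-functions}

We apply Theorem~\ref{thm:main} to two representations. The first is the character $\rho_{1/2}$ with $W=\Z_\ell[\sqrt q]$ that factors through $\Gal(\Fqbar/\F_q)$ and sends Frobenius to $\sqrt q$. The second is the Tate module $T_\ell A$ of an abelian variety. Both satisfy (A3). For $\rho_{1/2}\cong\rho_{1/2}^\vee(1)$ this is because $\sqrt q$ is not a root of unity. For $T_\ell A$ it is because an abelian variety has finite $\ell$-power torsion over a local field of characteristic $p$.

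\begin{lemma}\label{lem:zero}
If $L(\frac12,\chi)=0$, then $\chi$ is exceptional for $\rho_{1/2}$. If $L(A,\chi,1)=0$, then $\chi$ is exceptional for $T_\ell A$.
\end{lemma}

\begin{proof}
By complex conjugation, central vanishing for $\chi$ is equivalent to central vanishing for $\chi^{-1}$. Let $\mathcal F$ be the $\overline\Q_\ell$-sheaf $\rho\otimes\chi$ on $U=\P^1\setminus S$, and let $i:U\to\P^1$ be the inclusion. By the Grothendieck trace formula, a central zero gives the eigenvalue $1$ for Frobenius on $H^1(\P^1_{\Fqbar},i_*\mathcal F)$. This space injects into $H^1(U_{\Fqbar},\mathcal F)$. By Hochschild--Serre, $H^1(G_{K,S},\mathcal F)$ surjects onto the Frobenius invariants of the latter.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dirichlet}]
Take an odd prime $\ell\mid r$. Condition (A1) holds for $\rho_{1/2}$, since $W/\ell=\F_\ell[\sqrt q]$. Condition (A2) is automatic when $r$ is not a prime power.

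Otherwise let $d$ be the order of $q$ modulo $\ell$. An element of $G_K$ of degree $d$ fixes $\mu_\ell$ and acts by $(\sqrt q)^d\equiv\pm1\bmod\ell$. The sign is $-1$ if $d$ is even, and also if $\sqrt q$ is an integer of even order modulo $\ell$. If $d$ is odd and $\sqrt q$ is irrational, we choose the embedding $\overline\Q\subset\overline\Q_\ell$ so that the sign is $-1$. So (A2) holds in every case, and Theorem~\ref{thm:main} and Lemma~\ref{lem:zero} apply.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:curves}]
Up to factors that are finite and nonzero at $\frac12$, the function $Z_{C_\chi}(s)$ is $\prod_{0<j<r}L(s,\chi^j)$. The order of each $\chi^j$ satisfies the hypothesis of Theorem~\ref{thm:dirichlet}, so the preceding proof supplies an admissible triple for it. Apply Theorem~\ref{thm:main} to each $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abelian}]
Absolute irreducibility of $A[\ell]$ gives (A1), by Burnside's theorem. This proves (1). In (2), the matrix $-1\in\SL_2(\F_\ell)$ comes from an element fixing $\mu_\ell$, so (A2) holds as well. Thus, for a proportion $1-o(1)$ of $\chi$, none of $\chi,\dots,\chi^{r-1}$ is exceptional, each being tested at a prime $\ell$ dividing its order. By the Kummer map, no nontrivial character of $\Gal(K_\chi/K)$ then occurs in $A(K_\chi)\otimes\overline\Q$.
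\end{proof}

The last proof starts from the description of $2$-torsion used in \cite{ELS}, but keeps track of its module structure as well as its eigenvalues. The parity of a central zero, used at the end, is also the starting point of \cite{Shen}.

\begin{proof}[Proof of Theorem~\ref{thm:prime}]
Let $f$ be the conductor, of degree $n$. Up to a possible factor $1\pm q^{-s}$, the function $L(s,\chi)$ is the numerator of the zeta function of a curve $y^2=cf(x)$ with $c\in\F_q^\times$. Let $J$ be its Jacobian.

Let $t$ act as Frobenius. Then $J[2]$ is a subquotient of the permutation module on the roots of $f$, which is $\F_2[t]/(t^n-1)$. A subquotient of a cyclic $\F_2[t]$-module is cyclic. By Nakayama's lemma, $T_2J$ is a cyclic $\Z_2[t]$-module. So the minimal and characteristic polynomials of Frobenius agree. Frobenius acts semisimply on the rational Tate module of an abelian variety over a finite field, so this polynomial has simple roots. Hence every zero of $L(s,\chi)$ is simple.

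Frobenius multiplies the Weil pairing by $q$. The pairing therefore restricts to a nondegenerate alternating form on the $\sqrt q$-eigenspace. That eigenspace has even dimension, and its dimension is at most $1$, so it is zero. Thus $L(\frac12,\chi)\neq0$.
\end{proof}

\end{document}
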